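\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Betti numbers of coverings of K\"ahler manifolds]{Betti numbers of coverings of K\"ahler manifolds and the Singer conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we bound the Betti numbers of a covering of a compact K\"ahler manifold, outside the middle degree, by a Seshadri constant of the diagonal. We then show that this constant is infinite for the universal covering if the K\"ahler class vanishes on $\pi_2$. As a consequence, the conjectures of Singer and Hopf hold for all closed aspherical K\"ahler manifolds. We also show that the normalized off-middle Betti numbers of their finite coverings decay polynomially in the systole.
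\end{abstract}

\maketitle

\section{Introduction}

\subsection{$L^2$-Betti numbers}
Let $X$ be a closed connected Riemannian manifold with universal covering $\tX$ and fundamental group $\Gamma$. Let $\{\alpha_j\}$ be an orthonormal basis of the space of $L^2$ harmonic $k$-forms on $\tX$. Following Atiyah \cite{At}, the $k$-th $L^2$-Betti number of $X$ is
\begin{equation}\label{betti}
b_k^{(2)}(X)=\int_{\tX/\Gamma}\sum_j|\alpha_j|^2.
\end{equation}
The alternating sum of these numbers is the Euler characteristic $\chi(X)$. Recall that $X$ is \emph{aspherical} if $\tX$ is contractible. We refer to \cite[Chapter 11]{Lu2} for the history of the following problem.

\begin{conjecture}\label{conj}
Let $X$ be a closed aspherical manifold of real dimension $2n$.

(1). (Singer) $b_k^{(2)}(X)=0$ for $k\neq n$.

(2). (Hopf, Thurston) $(-1)^n\chi(X)\geq 0$.
\end{conjecture}

Part (1) implies part (2). For a K\"ahler manifold $(X,\omega)$, Gromov \cite{Gr} proved (1) when $\omega$ has a bounded primitive on $\tX$. Cao-Xavier \cite{CX} and Jost-Zuo \cite{JZ} allowed primitives of linear growth, which covers nonpositive sectional curvature. Asphericity provides a primitive, but gives no control of its growth.

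Liu-Maxim-Wang \cite{LMW} proposed an approach to (2) for projective manifolds through perverse sheaves. It was developed by Arapura-Wang \cite{AW} and by Deng-Wang \cite{DW}, who proved (2) for projective manifolds with linear fundamental group. See \cite{AMW} for Hodge-theoretic variants, \cite{Ar} for related results, and \cite{ADL} for complex surfaces.

\subsection{Growth of Betti numbers in finite coverings}
By L\"uck's theorem \cite{Lu1}, $b_k^{(2)}(X)$ is the limit of $b_k(Y)/N$ along any tower of finite Galois coverings $Y\to X$ converging to $\tX$, where $N$ is the degree. When $b_k^{(2)}(X)=0$, Clair-Whyte \cite{CW} bounded $b_k(Y)/N$ by a multiple of $1/\log\sys(Y)$. Here $\sys(Y)$ is the length of a shortest noncontractible loop in $Y$. Better rates are known under spectral or curvature assumptions \cite{CW,DS}. For congruence coverings of arithmetic ball quotients of dimension $n$, the bound predicted by Sarnak-Xue \cite{SX} is $N^{k/n+o(1)}$ for $k\leq n$.

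On the algebraic side, Di Cerbo-Di Cerbo \cite{DD} showed that Seshadri constants become arbitrarily large on coverings of a variety with large algebraic fundamental group. Seshadri constants along the diagonal appear in the work of Hwang-To \cite{HT}. Classes on a self-product with very unequal weights on the two factors go back to Vojta \cite{Vo}.

\subsection{Main results}
From now on $(X,\omega)$ is a compact connected K\"ahler manifold of complex dimension $n\geq1$.

\noindent\textbf{Notations.} A \emph{covering} is a pair $(Y,G)$ of one of the following two kinds.
\begin{itemize}
\item $Y\to X$ is a connected unramified covering of finite degree $N$, and $G$ is trivial. We put $b_k(Y,G)=b_k(Y)$.
\item $Y=\tX$ and $G=\Gamma$. We put $N=1$ and $b_k(Y,G)=b_k^{(2)}(X)$.
\end{itemize}
In both cases $b_k(Y,G)$ is given by \eqref{betti} with $(Y,G)$ in place of $(\tX,\Gamma)$. Let
$$V=(Y\times Y)/G,$$
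where $G$ acts diagonally. This is a covering space of $X\times X$. The image $\Delta\subset V$ of the diagonal is compact and covers $X$ with degree $N$. The pull-backs of $\omega$ from the two factors are $\omega_1$ and $\omega_2$. The distance in $Y$ defines a proper function $d$ on $V$. The letters $C,c$ denote positive constants which may change from line to line. Unless otherwise stated, they depend only on $(X,\omega)$ and on the parameter $\kappa$ below.

For $\kappa>0$, the \emph{Seshadri constant of the diagonal} $\eps_\kappa(Y)\in[0,\infty]$ is the supremum of all $\eps>0$ with the following property. There is a smooth real function $\psi$ on $V\setminus\Delta$, vanishing outside a compact subset of $V$, such that
\begin{equation}\label{sesh}
\psi\leq\log d^2+O(1)\ \text{ near }\Delta,\qquad \kappa\omega_1+\eps^{-1}\omega_2+\ddb\psi\geq0.
\end{equation}

\begin{theorem}\label{bound}
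For every covering $(Y,G)$, every $\kappa>0$ and every $k\neq n$,
$$b_k(Y,G)\leq\frac{C\,N}{\eps_\kappa(Y)^{|n-k|}}.$$
\end{theorem}

The exponent is optimal in every degree (cf. Remark \ref{sharp}). When $\eps_\kappa(Y)$ has order $N^{1/n}$, the bound is $CN^{k/n}$ for $k<n$, which is the Sarnak-Xue exponent.

We say that $\omega$ \emph{vanishes on $\pi_2$} if its integral over every sphere $S^2\to X$ is zero. Equivalently, $\omega$ is exact on $\tX$. This is automatic if $X$ is aspherical.

\begin{theorem}\label{singer}
If $\omega$ vanishes on $\pi_2$, then $\eps_\kappa(\tX)=\infty$ for some $\kappa$, and
$$b_k^{(2)}(X)=0\qquad\text{for all }k\neq n.$$
In particular, Conjecture \ref{conj} holds for every closed aspherical K\"ahler manifold.
\end{theorem}

We do not assume that $X$ is projective, or that $\Gamma$ is linear or residually finite. Our method says nothing about aspherical manifolds which are not K\"ahler.

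\begin{corollary}\label{hopf}
Let $M$ be a closed connected complex submanifold, of dimension $m\geq 1$, of a closed aspherical K\"ahler manifold. Then
$$(-1)^{m-p}\chi(M,\Omega_M^p)\geq0\quad(0\leq p\leq m),\qquad (-1)^m\chi(M)\geq|\sigma(M)|,$$
where $\sigma(M)$ is the signature, taken to be zero for odd $m$.
\end{corollary}

For finite coverings, which need not be Galois, we get a polynomial rate.

\begin{theorem}\label{rate}
If $\omega$ vanishes on $\pi_2$, then every connected covering $Y\to X$ of finite degree $N$ satisfies
$$b_k(Y)\leq C\,N\,\sys(Y)^{-\frac{|n-k|}{2n}}.$$
\end{theorem}

The idea is to estimate the Hodge norm of the class of $\Delta$ in two ways. For the product metric $\kappa\omega_1+\eps^{-1}\omega_2$, the K\"unneth components of $\Delta$ detect the Betti numbers, weighted by powers of $\eps$. On the other hand, the Hodge norm depends only on the K\"ahler class. A function as in \eqref{sesh} gives a metric, in a comparable class, for which $\Delta$ has a tubular neighborhood of fixed size. A Thom form then has bounded norm.

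Several ingredients are borrowed. The concentration of a K\"ahler form along the diagonal and the gluing of potentials along a base locus follow Demailly-P\u{a}un \cite{DP}. The passage from Seshadri constants to large neighborhoods is in the spirit of McDuff-Polterovich \cite{MP}. The line bundles on $\tX$ on which $\Gamma$ acts projectively were used by Gromov \cite{Gr}, and we count their sections with Atiyah's $\Gamma$-dimension \cite{At}. We also use a theorem of Collins-Tosatti \cite{CT}.

\textbf{Outlines.} Section 2 contains the local estimates near the diagonal, the invariance of Hodge norms and a gluing lemma. Theorem \ref{bound} is proved in Section 3. In Section 4, we construct potentials on the universal covering. Theorems \ref{singer} and \ref{rate} and Corollary \ref{hopf} are deduced in Section 5. The results quoted as Facts are stated in Appendix A.

\section{Basic estimates}

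\subsection{A defining function for the diagonal}
Fix $r_0\in(0,1)$ smaller than the injectivity radius of $X$. Cover $X$ by finitely many coordinate charts $(U_\alpha,z_\alpha)$ of diameter less than $r_0/2$. Take a partition of unity $\{\chi_0\}\cup\{\chi_\alpha\}$ on $X\times X$, with $\chi_\alpha$ supported in $U_\alpha\times U_\alpha$ and $\chi_0$ supported away from the diagonal. Define
$$\rho(x,y)=\chi_0(x,y)+\sum_\alpha\chi_\alpha(x,y)\,|z_\alpha(y)-z_\alpha(x)|^2.$$
This function equals $1$ at distance at least $r_0/2$. For any covering, we lift it to $\{d<r_0\}\subset V$ and extend it by $1$. The result is a smooth function $\rho$ on $V$, positive off $\Delta$ and comparable with $d^2$ near $\Delta$.

Near a point of $\Delta$ we use holomorphic coordinates $z=z(x)$ and $v=z(y)-z(x)$. We have $z_\alpha(y)-z_\alpha(x)=M_\alpha v$ with $M_\alpha$ holomorphic and invertible. Hence
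\begin{equation}\label{rho}
\rho=|v|^2_{h(z,v)}
\end{equation}
for a smooth positive definite Hermitian matrix $h(z,v)$. The matrices $h(z,0)$ define a Hermitian metric $h$ on the holomorphic tangent bundle $\pi:T\Delta\to\Delta$, pulled back from $X$. We write $w$ for the fiber variable of $T\Delta$.

\begin{lemma}\label{model}
There is $A\geq1$, depending only on $(X,\omega)$ and the choices above, such that:
\begin{itemize}
\item[(1).] $\ddb\log\rho\geq-A(\omega_1+\omega_2)$ on $V\setminus\Delta$.
\item[(2).] $\Omega_*:=A\pi^*\omega+\ddb\log(1+|w|_h^2)$ is a K\"ahler form on $T\Delta$.
\item[(3).] Off the zero section, $\ddb\log|w|_h^2\leq A\pi^*\omega$ on vectors which are horizontal for the Chern connection of $h$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $s$ be a holomorphic section of a Hermitian bundle with Chern connection $D$ and curvature $\Theta$, and let $b\geq0$. The Levi form of $\log(|s|^2+b)$ on a vector $\xi$ is
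$$\frac{|D_\xi s|^2}{|s|^2+b}-\frac{|\langle D_\xi s,s\rangle|^2}{(|s|^2+b)^2}-\frac{\langle\Theta(\xi,\bar\xi)s,s\rangle}{|s|^2+b}.$$
The first two terms add up to at least $b|D_\xi s|^2/(|s|^2+b)^2$, and they vanish if $D_\xi s=0$. The last term is bounded by the curvature. Part (1) follows from \eqref{rho} and the compactness of $X\times X$. For (2) and (3), take the tautological section of $\pi^*T\Delta$. Then $D_\xi s$ is the vertical part of $\xi$, and the curvature is pulled back from $X$.
\end{proof}

We will rescale the normal directions. For small $\delta>0$, consider
$$e_\delta:T\Delta\to V,\qquad e_\delta(x,w)=(x,\exp_x(\delta w)).$$
In the holomorphic coordinates $(z,v/\delta)$ on $V$, the map $e_\delta$ converges to the identity in $C^\infty_{\rm loc}$ as $\delta\to0$. Together with \eqref{rho}, this gives the following limits in $C^\infty_{\rm loc}(T\Delta)$. The pulled-back complex structure converges to that of $T\Delta$, and
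\begin{equation}\label{rescale}
\delta^{-2}e_\delta^*\rho\longrightarrow|w|_h^2,\qquad e_\delta^*\beta\longrightarrow\pi^*(\beta|_\Delta)
\end{equation}
for every fixed smooth form $\beta$ on $V$.

\subsection{Invariance of Hodge norms}
On a compact manifold, the next lemma is a familiar consequence of the Hodge-Riemann relations.

\begin{lemma}\label{norm}
Let $\Omega$ and $\Omega'=\Omega+\ddb\phi$ be complete K\"ahler forms on $V$, where $\phi$ is smooth with compact support. Let $K$ and $u$ be smooth closed $L^2$ forms of complementary degrees. Then
$$\Big|\int_Vu\wedge K\Big|\leq\|u\|_{\Omega'}\,\|K\|_{\Omega}.$$
\end{lemma}

\begin{proof}
The two metrics have the same $L^2$ forms. They also have the same $L^2$-closure $\mathcal{B}$ of the differentials of compactly supported forms. Let $\mathcal{H}$ and $\mathcal{H}'$ be the two spaces of $L^2$ harmonic forms, and let $P$ be the $\Omega'$-orthogonal projection onto $\mathcal{H}'$. By Fact 1, $P$ preserves bidegrees, and $P\alpha-\alpha\in\mathcal{B}$ for closed $\alpha$.

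Let $\alpha\in\mathcal{H}$. The form $\Omega'\wedge P\alpha$ lies in $\mathcal{H}'$, and
$$\Omega'\wedge P\alpha-\Omega\wedge\alpha=\Omega'\wedge(P\alpha-\alpha)+\ddb\phi\wedge\alpha\in\mathcal{B}.$$
So $P(\Omega\wedge\alpha)=\Omega'\wedge P\alpha$. Therefore $P:\mathcal{H}\to\mathcal{H}'$ respects the Hodge and Lefschetz decompositions, which are orthogonal on both sides.

If $\alpha$ is primitive of type $(p,q)$, then $\|\Omega^j\wedge\alpha\|_\Omega^2$ is a multiple of
$$\int_V\alpha\wedge\bar\alpha\wedge\Omega^{2n-p-q}$$
by a constant depending only on $n,j,p,q$. By Fact 1, this integral is unchanged when $(\alpha,\Omega)$ is replaced by $(P\alpha,\Omega')$. Hence $P:\mathcal{H}\to\mathcal{H}'$ is an isometry.

Let $K_0\in\mathcal{H}$ be the harmonic part of $K$. Then $\int u\wedge K=\int u\wedge PK_0$ and $\|PK_0\|_{\Omega'}=\|K_0\|_\Omega\leq\|K\|_\Omega$. The lemma follows from the Cauchy-Schwarz inequality.
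\end{proof}

\subsection{Removing compact singular sets}
The following lemma removes all poles of a potential other than the one along $\Delta$. Its point is that the cost does not depend on the set of poles.

\begin{lemma}\label{glue}
Let $Z\supset\Delta$ be a compact analytic subset of $V$ such that $\omega_1-\omega_2$ is exact in a neighborhood of $Z$. Let $\psi$ be a smooth function on $V\setminus Z$ which tends to $-\infty$ along $Z$ and vanishes outside a compact set $S\subset V$. Assume that, for some $\kappa,t>0$,
$$\psi\leq\log\rho+O(1)\ \text{ near }\Delta,\qquad\kappa\omega_1+t\omega_2+\ddb\psi\geq0.$$
Put $\kappa'=\max(2\kappa,2A+1)$. Then there is $f\in C^\infty(V)$, supported in $S\cup\{d\leq r_0\}$, such that
$$\kappa'\omega_1+2t\omega_2+\ddb(\log\rho+f)\geq0\quad\text{on }V\setminus\Delta.$$
\end{lemma}

\begin{proof}
Consider the closed form
$$\alpha=(A+1)\omega_1-A\omega_2=\tfrac12(\omega_1+\omega_2)+(A+\tfrac12)(\omega_1-\omega_2).$$
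Near $Z$ it is cohomologous to the K\"ahler form $\frac12(\omega_1+\omega_2)$, so it satisfies the numerical conditions of Fact 2. Hence there is a smooth function $g$ on a neighborhood $U$ of $Z$ with $\alpha+\ddb g>0$. By Lemma \ref{model} (1),
$$\ddb(\log\rho+g)\geq-A(\omega_1+\omega_2)-\alpha=-(2A+1)\omega_1\quad\text{on }U\setminus\Delta.$$

Choose open sets $Z\subset U''\Subset U'\Subset U$ with $U'\subset S$. Choose $M$ so large that $\log\rho+g-M<2\psi-1$ on $U'\setminus U''$. With the regularized maximum of Fact 3, define
$$\varphi=\begin{cases}\widetilde{\max}\,(2\psi,\ \log\rho+g-M)&\text{on }U',\\ 2\psi&\text{on }V\setminus U''.\end{cases}$$
The two definitions agree on the overlap.

The difference $2\psi-\log\rho$ tends to $-\infty$ at every point of $Z$. This is clear off $\Delta$, and near $\Delta$ the difference is at most $\log\rho+O(1)$. So $\varphi=\log\rho+g-M$ near $Z$, and $f=\varphi-\log\rho$ is smooth on $V$. Both arguments of the maximum satisfy $\ddb(\cdot)\geq-\kappa'\omega_1-2t\omega_2$, hence so does $\varphi$.
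\end{proof}

\section{Proof of Theorem \ref{bound}}

We first turn a potential into a metric for which the diagonal has a Thom form of bounded norm.

\begin{proposition}\label{thom}
Let $0<t\leq1$. Suppose that $f\in C_c^\infty(V)$ satisfies
\begin{equation}\label{pos}
\kappa\omega_1+t\omega_2+\ddb(\log\rho+f)\geq0\quad\text{on }V\setminus\Delta.
\end{equation}
Put $\Omega=(\kappa+2A+1)\omega_1+2t\omega_2$. Then there are a K\"ahler form $\Omega'=\Omega+\ddb\phi$, with $\phi\in C_c^\infty(V)$, and a compactly supported closed $2n$-form $u$, Poincar\'e dual to $\Delta$, such that
$$\|u\|^2_{\Omega'}\leq CN.$$
The constant $C$ does not depend on $t$, $f$ or the covering.
\end{proposition}

\begin{proof}
Write $\beta=\kappa\omega_1+t\omega_2+\ddb f$. Pull \eqref{pos} back by $e_\delta$ and let $\delta\to0$. By \eqref{rescale},
$$\pi^*(\beta|_\Delta)+\ddb\log|w|_h^2\geq0$$
off the zero section. Lemma \ref{model} (3) then gives $\beta|_\Delta\geq-A\omega$. Hence
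$$\beta':=\beta|_\Delta+(A+1+t)\omega$$
is a K\"ahler form on $\Delta$, in the class $(\kappa+A+1+2t)[\omega]$.

For $\delta>0$, put
$$\Omega_\delta=\Omega+\ddb\Big(f+\log\frac{\rho+\delta^2}{1+\delta^2}\Big).$$
The potential is smooth with compact support. By \eqref{rescale},
\begin{equation}\label{limit}
e_\delta^*\Omega_\delta\longrightarrow\Omega_\infty:=\pi^*\beta'+\Omega_*\quad\text{in }C^\infty_{\rm loc}(T\Delta).
\end{equation}
We check that $\Omega_\delta$ is positive for small $\delta$. Let $R$ be a large number, depending on $f$ and $t$ but not on $\delta$.

\noindent\textbf{(Case 1)} $\rho\geq R\delta^2$. Put $\tau=\rho/(\rho+\delta^2)$, so that $1-\tau\leq1/R$. Since $\log(\rho+\delta^2)$ is a convex function of $\log\rho$ with derivative $\tau$, we get from \eqref{pos}
$$\ddb\log(\rho+\delta^2)\geq\tau\,\ddb\log\rho\geq-\tau\beta.$$
Thus $\Omega_\delta\geq(1-\tau)\beta+\omega_1+t\omega_2$. The form $\beta$ is bounded on $V$, so this is positive if $R$ is large. We fix such an $R$.

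\noindent\textbf{(Case 2)} $\rho\leq R\delta^2$. For small $\delta$, this region lies in the image under $e_\delta$ of a fixed compact subset of $T\Delta$. As $\Omega_\infty\geq\Omega_*>0$, positivity for small $\delta$ follows from \eqref{limit}.

Now fix a Thom form of $TX$ supported in $\{|w|_h\leq1\}$. Let $u_*$ be its pull-back to $T\Delta$, and let $u_\delta$ be the push-forward of $u_*$ by the embedding $e_\delta|_{\{|w|_h<2\}}$. Then $u_\delta$ is Poincar\'e dual to $\Delta$. Since $\Omega_\infty\geq\Omega_*$, we have $|u_*|_{\Omega_\infty}\leq|u_*|_{\Omega_*}\leq C$ pointwise. Therefore
$$\lim_{\delta\to0}\|u_\delta\|^2_{\Omega_\delta}=\|u_*\|^2_{\Omega_\infty}\leq C\int_{|w|_h\leq1}(\pi^*\beta'+\Omega_*)^{2n}=C\sum_{j=0}^n\binom{2n}{j}\int_\Delta\beta'^j\wedge\sigma_j,$$
where $\sigma_j$ is the integral of $\Omega_*^{2n-j}$ over the unit balls in the fibers. Each $\sigma_j$ is the pull-back of a fixed smooth form on $X$. Since $\beta'$ is positive,
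$$\Big|\int_\Delta\beta'^j\wedge\sigma_j\Big|\leq C\int_\Delta\beta'^j\wedge\omega^{n-j}=C(\kappa+A+1+2t)^jN\int_X\omega^n\leq CN.$$
It remains to take $\Omega'=\Omega_\delta$ and $u=u_\delta$ with $\delta$ small.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{bound}.}
The Hodge star gives $b_k(Y,G)=b_{2n-k}(Y,G)$, so we may assume $k>n$. Write $b=b_k(Y,G)$. Local elliptic estimates give $b\leq CN$, so we may also assume $\eps_\kappa(Y)>2$.

Take $2<\eps<\eps_\kappa(Y)$ and a function $\psi$ as in \eqref{sesh}. The form $\omega_1-\omega_2$ restricts to zero on $\Delta$, so it is exact on a tubular neighborhood. Lemma \ref{glue} with $Z=\Delta$ gives \eqref{pos}, with $\kappa'$ in place of $\kappa$ and $t=2/\eps$. Let $\Omega=\lambda\omega_1+2t\omega_2$, $\Omega'$ and $u$ be given by Proposition \ref{thom}, where $\lambda=\kappa'+2A+1$.

Let $\{\alpha_j\}$ be an orthonormal basis of the real $L^2$ harmonic $k$-forms on $Y$. Consider the $2n$-form
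$$K(x,y)=\sum_j\alpha_j(x)\wedge(*\alpha_j)(y)$$
on $Y\times Y$. It is the kernel of the harmonic projection. The series converges in $C^\infty_{\rm loc}$ and does not depend on the basis. So $K$ is closed and descends to $V$. By \eqref{betti}, $\int_\Delta K=b$.

Integrating first in $y$, we see that $\|K\|^2_{\omega_1+\omega_2}=b$. Multiplying the metric of $Y$ by $\mu$ multiplies the squared $L^2$ norm of an $l$-form by $\mu^{n-l}$. Hence
$$\|K\|_\Omega^2=\lambda^{n-k}(2t)^{k-n}\,b\leq C\eps^{n-k}\,b.$$
Lemma \ref{norm} now yields
$$b^2=\Big|\int_Vu\wedge K\Big|^2\leq\|u\|_{\Omega'}^2\,\|K\|_\Omega^2\leq CN\eps^{n-k}\,b.$$
We conclude by letting $\eps\to\eps_\kappa(Y)$.\qed

\begin{remark}\label{sharp}
Let $X=\Sigma^n$ with a product metric, where $\Sigma$ is a curve of genus at least $2$. Let $Y=\Sigma_l^n$, where $\Sigma_l\to\Sigma$ is a covering of degree $l$ and genus $g$. Then $N=l^n$, and $b_k(Y)$ has order $l^k$ for $k\leq n$.

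The kernel bundle of a line bundle of degree $2g+1$ on $\Sigma_l$ is semistable \cite{EL}, of slope greater than $-2$. It follows that a class of bidegree $(2g+2,3)$ minus the diagonal is ample on $\Sigma_l\times\Sigma_l$. This gives a function $\psi_j$ as in \eqref{sesh} for each factor, with $\kappa$ independent of $l$ and $\eps=cl$. The function $\log\sum_je^{\psi_j}$ shows that $\eps_\kappa(Y)\geq cl$. So both sides of Theorem \ref{bound} have the same order for every $k\neq n$.
\end{remark}

\section{Potentials on the universal covering}

In this section $\omega$ vanishes on $\pi_2$ and $V=(\tX\times\tX)/\Gamma$. All constants $C,c$ depend only on $(X,\omega)$.

\begin{proposition}\label{potential}
For every $a\geq1$ there is $f\in C^\infty(V)$, supported in $\{d\leq Ca^{2n}\}$, such that
$$(2A+1)\omega_1+\frac2a\,\omega_2+\ddb(\log\rho+f)\geq0\quad\text{on }V\setminus\Delta.$$
\end{proposition}

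Write $\omega=\mathrm{d}\theta$ on $\tX$. For real $\mu>0$, let $L_\mu$ be the trivial Hermitian line bundle with connection $\mathrm{d}-i\mu\theta$. It is a holomorphic line bundle with $i\Theta(L_\mu)=\mu\omega$. For each $\gamma\in\Gamma$, choose a real primitive of $\gamma^*\theta-\theta$. This lifts $\gamma$ to a unitary holomorphic automorphism of every $L_\mu$, compatibly with tensor products. The words \emph{invariant} and \emph{equivariant} refer to these lifts. We do not need them to satisfy the group law.

Fix a large $m$, to be chosen in Lemma \ref{bergman}. Give $\tX\times\tX$ the metric
$$\Omega_a=a\omega_1+\omega_2.$$
Let $H$ be the Hilbert space of $L^2$ holomorphic sections of $L_{ma}\boxtimes L_m$, whose curvature is $m\Omega_a$. Let $H_s\subset H$ be the closed subspace of sections vanishing to order at least $s$ along the diagonal.

For a Hilbert space $F$ of $L^2$ holomorphic sections with orthonormal basis $\{\sigma_j\}$, put $B_F=\sum_j|\sigma_j|^2$. If $F\subset H$ is invariant under the diagonal action, then $B_F$ is a smooth function on $V$.

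We need the following three lemmas, whose proofs are given afterwards.

\begin{lemma}\label{exact}
The form $\omega_1-\omega_2$ is exact on $V$.
\end{lemma}

\begin{lemma}\label{bergman}
There are $m,c_0,C>0$, independent of $a$, such that $B_H\geq 2c_0$ and every closed subspace $F\subset H$ has the following properties.
\begin{itemize}
\item[(1).] $B_F$, $\partial B_F$ and $\ddb B_F$ are bounded by $C$ with respect to $\Omega_a$.
\item[(2).] $\ddb\log B_F\geq-m\Omega_a$ wherever $B_F>0$.
\item[(3).] $B_F(p)\leq C\int_{U_p}B_F\,\Omega_a^{2n}$ for every point $p$. Here $U_p$ is a neighborhood of $p$, of $\Omega_a$-diameter at most $C$, which embeds in $V$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{codim}
For every integer $s\geq1$,
$$\int_V(B_H-B_{H_s})\,\Omega_a^{2n}\leq Cs^n(a+s)^n.$$
\end{lemma}

\noindent\textbf{Proof of Proposition \ref{potential}.}
The manifold $V$ covers the compact manifold $X\times X$. By smoothing the Lipschitz function $d$, we get a smooth function $r$ with $|r-d|\leq1$ whose gradient and Hessian are bounded with respect to $\omega_1+\omega_2$. For an integer $j\geq2$, let $S_j=\{j\leq r\leq j+1\}$. Let $\eta_j=\eta(r-j)$, where $\eta$ is a fixed smooth function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1/2,\infty)$.

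Let $F\subset H$ be closed and invariant, with $B_F\geq c_0$ on $S_j$. Since $\omega_1+\omega_2\leq\Omega_a$, Lemma \ref{bergman} (1)-(2) gives
\begin{equation}\label{cut}
\ddb(\eta_j\log B_F)\geq-C_1\Omega_a
\end{equation}
away from the zeros of $B_F$ in $\{r\leq j\}$. Here $\eta_j\log B_F$ is extended by zero to $\{r\geq j+1\}$. The constant $C_1\geq1$ does not depend on $a$, $j$ or $F$.

Now take $s=\lceil C_1a\rceil$ and $F=H_s$. Suppose that $B_F(p)<c_0$ for some $p\in S_j$. Then $B_{H\ominus F}(p)>c_0$, so $\int_{U_p}B_{H\ominus F}\,\Omega_a^{2n}\geq c$ by Lemma \ref{bergman} (3). Moreover, $U_p\subset\{|r-j|\leq C\}$. By Lemma \ref{codim}, this happens for at most $Ca^{2n}$ values of $j$. Hence there is $j\leq Ca^{2n}$ such that $B_F\geq c_0$ on $S_j$. For this $j$, put
$$Z=\{B_F=0\}\cap\{r\leq j\},\qquad\psi=\frac{\eta_j\log B_F}{C_1a}.$$

Since $B_F$ has no zero on $S_j$, the set $Z$ is a compact analytic subset of $V$, and it contains $\Delta$. By the Schwarz lemma, $B_F=O(\rho^s)$ near $\Delta$. So $\psi\leq\log\rho+O(1)$ there. By \eqref{cut},
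$$\omega_1+a^{-1}\omega_2+\ddb\psi\geq0\quad\text{on }V\setminus Z.$$
In view of Lemma \ref{exact}, we can apply Lemma \ref{glue} with $\kappa=1$ and $t=1/a$. This gives the required $f$.\qed

\

\noindent\textbf{Proof of Lemma \ref{exact}.}
The first projection $V\to X$ is a fiber bundle with simply connected fiber $\tX$. By the Serre spectral sequence,
$$H^2(X,\mathbb{R})\longrightarrow H^2(V,\mathbb{R})\longrightarrow H^2(\tX,\mathbb{R})$$
is exact. The class of $\omega_1-\omega_2$ vanishes on the fiber, so it comes from $X$. It also vanishes on the section $\Delta$. Hence it is zero.\qed

\

\noindent\textbf{Proof of Lemma \ref{bergman}.}
By compactness, every point of $X$ is the center of a chart $\{|z|<2\}$ in which $\omega$ is uniformly comparable with the Euclidean metric. We may write $\omega=\ddb\varphi$ there, where $\varphi$ vanishes to second order at $0$ and has uniformly bounded derivatives of each order. For $a\geq1$, the form $a\omega$ and the potential $a\varphi$ have the same properties in the ball $\{|\sqrt a\,z|<2\}$, with respect to the coordinate $\sqrt a\,z$.

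Taking products, we get a chart $U_p=\{|\zeta|<2\}\subset\mathbb{C}^{2n}$ centered at each $p\in\tX\times\tX$. In it $\Omega_a=\ddb\Phi$ with $\Phi(0)=0$, and all the bounds above hold uniformly in $a$ and $p$. The line bundle has a holomorphic frame $e$ on $U_p$ with $|e|^2=e^{-m\Phi}$.

We first choose $m$. Let $\chi\geq0$ be a fixed cutoff function supported in $\{|\zeta|<1\}$ and equal to $1$ near $0$. Put $\vartheta=2n\chi\log|\zeta|^2\leq0$. Both $\ddb\vartheta$ and the Ricci form of $\Omega_a$ are at least $-C\Omega_a$. So Fact 4 applies for some $m$ independent of $a$ and $p$. It gives a solution of $\bar\partial\sigma=\bar\partial(\chi e)$ with $\int|\sigma|^2e^{-\vartheta}\leq C$. Near $p$, the section $\sigma$ is holomorphic and $e^{-\vartheta}$ is not integrable, so $\sigma(p)=0$. Thus $\chi e-\sigma\in H$ has $L^2$ norm at most $C$ and length $1$ at $p$. This proves $B_H\geq2c_0$.

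By the mean value inequality, $|\sigma(p)|^2\leq C\int_{U_p}|\sigma|^2\,\Omega_a^{2n}$ for all $\sigma\in H$. This gives $B_F\leq B_H\leq C$. Summing it over a basis of $F$ gives (3). Finally, $B_F=e^{-m\Phi}\|\mathbf{f}\|^2$ on $U_p$, where $\mathbf{f}$ is a uniformly bounded holomorphic map to $\ell^2$. The Cauchy estimates give (1), and (2) holds because $\log\|\mathbf{f}\|^2$ is plurisubharmonic.\qed

\

\noindent\textbf{Proof of Lemma \ref{codim}.}
Let $M$ be $\tX$ or $\tX\times\tX$. For a closed invariant space $F$ of $L^2$ holomorphic sections of a Hermitian bundle on $M$, put $\dim_\Gamma F=\int_{M/\Gamma}B_F$.

We recall why a bounded equivariant injection $F_1\to F_2$ forces $\dim_\Gamma F_1\leq\dim_\Gamma F_2$. Its polar decomposition gives an equivariant isometry $W:F_1\to F_2$. For an orthonormal basis $\{\sigma_j\}$ of $F_1$, the function
$$Q(p,p')=\Big|\sum_j(W\sigma_j)(p')\otimes\overline{\sigma_j(p)}\Big|^2$$
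does not depend on the basis, so it is invariant under the diagonal action on $M_1\times M_2$. Its integral in $p'$ is $B_{F_1}(p)$. Its integral in $p$ is $B_{WF_1}(p')\leq B_{F_2}(p')$. Integrating $Q$ over $(M_1\times M_2)/\Gamma$ in both orders proves the inequality.

Let $0\leq l<s$, and let $E_l$ be the space of $L^2$ holomorphic sections of
$$\operatorname{Sym}^lT^*\tX\otimes L_{m(a+1)}$$
on $(\tX,\omega)$. Taking the leading term along the diagonal is an equivariant map $H_l\to E_l$ with kernel $H_{l+1}$. It is bounded by the Cauchy estimates. Hence
\begin{equation}\label{dim}
\dim_\Gamma(H\ominus H_s)=\sum_{l<s}\dim_\Gamma(H_l\ominus H_{l+1})\leq\sum_{l<s}\dim_\Gamma E_l.
\end{equation}

At a point $x\in\tX$, choose holomorphic coordinates in which the metric is the identity up to $O(|z|^2)$. Choose also a frame of $L_{m(a+1)}$ with weight $O(a|z|^2)$. On a ball of radius $c(a+s)^{-1/2}$, the metric of the bundle above is then within a factor $C$ of a constant metric. By the mean value inequality,
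$$|\sigma(x)|^2\leq C(a+s)^n\|\sigma\|^2\qquad\text{for }\sigma\in E_l.$$
The rank of the bundle is at most $s^{n-1}$, so $B_{E_l}\leq Cs^{n-1}(a+s)^n$. Now the lemma follows from \eqref{dim}.\qed

\section{Proof of Theorem \ref{singer} and Theorem \ref{rate}}

Throughout this section $\kappa=2A+1$.

\noindent\textbf{Proof of Theorem \ref{singer}.}
Let $f$ be given by Proposition \ref{potential}. Then $\psi=\log\rho+f$ satisfies \eqref{sesh} with $\eps=a/2$. Since $a$ is arbitrary, $\eps_\kappa(\tX)=\infty$. Theorem \ref{bound} gives $b_k^{(2)}(X)=0$ for $k\neq n$. By Fact 5, $(-1)^n\chi(X)=b_n^{(2)}(X)\geq0$.\qed

\

\noindent\textbf{Proof of Corollary \ref{hopf}.}
The induced K\"ahler form of $M$ vanishes on $\pi_2(M)$. By Theorem \ref{singer}, the $L^2$-Hodge numbers $h^{p,q}_{(2)}(M)$ vanish for $p+q\neq m$. So Fact 5 gives
$$(-1)^{m-p}\chi(M,\Omega^p_M)=h^{p,m-p}_{(2)}(M)\geq0.$$
The second inequality follows from the identities $\chi(M)=\sum_p(-1)^p\chi(M,\Omega_M^p)$ and $\sigma(M)=\sum_p\chi(M,\Omega_M^p)$.\qed

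\

\noindent\textbf{Proof of Theorem \ref{rate}.}
Write $Y=\tX/\Lambda$. Let $\psi=\log\rho+f$ be as above, viewed as a $\Gamma$-invariant function on $\tX\times\tX$. It is supported in $\{d<R\}$, where $R=C_2a^{2n}$ for a constant $C_2$. If $\sys(Y)<4C_2$, the theorem follows from $b_k(Y)\leq CN$. Otherwise we choose $a\geq1$ such that $4R=\sys(Y)$.

We claim that the local isometry $\{d<R\}/\Lambda\to Y\times Y$ is injective, where $\Lambda$ acts diagonally. Indeed, suppose that $(x,y)$ and $(\gamma x,\gamma'y)$ both lie in $\{d<R\}$, with $\gamma,\gamma'\in\Lambda$. Then $\gamma^{-1}\gamma'$ moves $y$ by less than $2R<\sys(Y)$, so $\gamma=\gamma'$.

Therefore $\psi$ descends to a neighborhood of the diagonal in $Y\times Y$, and it extends by zero. The extension satisfies \eqref{sesh} with $\eps=a/2$. Hence
$$\eps_\kappa(Y)\geq c\,\sys(Y)^{\frac1{2n}},$$
and Theorem \ref{bound} completes the proof for $k\neq n$. For $k=n$, the statement is just $b_n(Y)\leq CN$.\qed

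\appendix
\section{Standard facts}

\noindent\textbf{Fact 1.} (\cite[Section 1]{Gr}, \cite[Chapters VI and VIII]{De}) On a complete K\"ahler manifold, let $\mathcal{H}$ be the space of $L^2$ harmonic forms. Let $\mathcal{B}$ be the $L^2$-closure of the differentials of smooth compactly supported forms. Then the space of closed $L^2$ forms is the orthogonal sum $\mathcal{H}\oplus\mathcal{B}$. Moreover, $\int\alpha\wedge\beta=0$ if $\alpha$ is closed and $L^2$ and $\beta\in\mathcal{B}$. The space $\mathcal{H}$ is stable under the bidegree decomposition, the Lefschetz operator and its adjoint. In particular, it has orthogonal Hodge and Lefschetz decompositions.

\

\noindent\textbf{Fact 2.} (\cite[Theorem 1.1]{CT}) Let $(M,\varpi)$ be a K\"ahler manifold, not necessarily compact or complete, and let $Z\subset M$ be a compact analytic subset. Let $\alpha$ be a smooth closed real $(1,1)$-form on $M$. Suppose that
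$$\int_W\alpha^j\wedge\varpi^{\dim W-j}>0$$
for every irreducible analytic subset $W\subset Z$ of positive dimension and every $1\leq j\leq\dim W$. Then $\alpha+\ddb g$ is K\"ahler on a neighborhood of $Z$, for some smooth real function $g$.

\

\noindent\textbf{Fact 3.} (\cite[Chapter I, Lemma 5.18]{De}) There is a smooth convex function $\widetilde{\max}$ on $\mathbb{R}^2$, nondecreasing in each variable, such that $\widetilde{\max}(x+b,y+b)=\widetilde{\max}(x,y)+b$, and $\widetilde{\max}(x,y)=\max(x,y)$ for $|x-y|\geq1$. Consequently, if $\ddb u_1\geq-\beta$ and $\ddb u_2\geq-\beta$, then $\ddb\,\widetilde{\max}(u_1,u_2)\geq-\beta$.

\

\noindent\textbf{Fact 4.} (\cite[Chapter VIII, Section 6]{De}) Let $L$ be a Hermitian holomorphic line bundle on a complete K\"ahler manifold $(M,\Omega)$. Let $\vartheta$ be a function which is smooth except for a logarithmic pole at one point, and assume
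$$i\Theta(L)+\operatorname{Ric}(\Omega)+\ddb\vartheta\geq\Omega.$$
Then for every $\bar\partial$-closed $L$-valued $(0,1)$-form $\xi$ with $\int|\xi|^2e^{-\vartheta}<\infty$, there is $\sigma$ with $\bar\partial\sigma=\xi$ and $\int|\sigma|^2e^{-\vartheta}\leq\int|\xi|^2e^{-\vartheta}$.

\

\noindent\textbf{Fact 5.} (\cite{At}) For a compact K\"ahler manifold $M$, define $h^{p,q}_{(2)}(M)$ by \eqref{betti}, using harmonic forms of type $(p,q)$. Then $b_k^{(2)}(M)=\sum_{p+q=k}h^{p,q}_{(2)}(M)$ by Fact 1, and
$$\chi(M)=\sum_k(-1)^kb_k^{(2)}(M),\qquad\chi(M,\Omega_M^p)=\sum_q(-1)^qh^{p,q}_{(2)}(M).$$

\end{document}
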